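\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, bm}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{thm}[defin]{Theorem}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\theoremstyle{remark}
\newtheorem{quest}[defin]{Question}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cW}{\check{\mathcal{W}}}
\newcommand{\cmu}{\bm{\check{\mu}}}
\newcommand{\Pmu}{\bm{\check{\mu}}_{\mathrm{Per}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\bO}{\bar{\Omega}}

\title[Perelman's entropy at low temperature]{Perelman's entropy at low temperature: degenerations of polarized manifolds and essential skeleta}
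\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the optimal value of Perelman's $\mu$-entropy over the K\"ahler metrics in a polarization, for positive values of the parameter $\lambda$.
This is Perelman's own range, and it lies outside Inoue's minimax conjecture.

Along a degeneration of Calabi--Yau or canonically polarized manifolds, we prove that the optimal value is $\frac{\lambda d}{2} \log \log |t|^{-1}$ up to lower order terms, where $d$ is the dimension of the essential skeleton.
It is bounded exactly when the limit has klt singularities.
Thus all K\"ahler metrics in the polarization collapse at least at the rate of the Strominger--Yau--Zaslow picture, with no assumption on their curvature, and this rate is attained by metrics with Ricci curvature bounded below.
In particular, for every $\lambda > 0$ the minimax equality with test configurations fails by arbitrarily large amounts.

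The lower bound comes from the monotonicity of the $W$-entropy along geodesic segments, and the upper bound from an auxiliary Monge--Amp\`ere equation.
The latter argument also shows that every rescaled Gromov--Hausdorff limit of degenerating polarized Calabi--Yau metrics has essential dimension $d$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this article, we ask what Perelman's entropy measures on a polarized manifold when its parameter is positive.
We find that it measures the position of the manifold in its moduli space, and we compute its growth toward the boundary.

Our starting point is Inoue's work \cite{Ino1} on Perelman's entropy and $\mu$-cscK metrics.
The answer is expressed by the essential skeleton of Kontsevich--Soibelman \cite{KS} (cf. \cite{NX}).

\subsection{Backgrounds: Perelman's entropy and degenerations}

\subsubsection{Perelman's entropy in a K\"ahler class}

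Let $(X, L)$ be a polarized manifold of dimension $n$ and $\mathcal{H} (X, L)$ be the space of K\"ahler metrics in $L$.
For a probability measure $\nu$ and a finite measure $m$, put $\Ent (\nu | m) := \int_X \log (d\nu/dm) d\nu$.
In the conventions of \cite{Ino1}, the $W$-entropy and the $\mu$-entropy are
\begin{gather}
\label{W}
\cW^\lambda (\omega, f) = - \int_X \big( s (\omega) + |\partial f|^2 \big) d\nu + \lambda \Ent (\nu | \omega^n) + \lambda (n + \log n!),
\\ \notag
\cmu^\lambda (\omega) = \sup_f \cW^\lambda (\omega, f),
\end{gather}
where $\nu = e^f \omega^n / \int_X e^f \omega^n$.
For $\lambda > 0$, the number $-\lambda^{-1} \cmu^\lambda (\omega)$ is Perelman's $\mu (g, 1/2\lambda)$ from \cite{Per}, up to an additive constant.
So $\cmu^\lambda (\omega)$ is large when $\omega$ is collapsed.
We are interested in the invariant
\[ \Pmu^\lambda (X, L) := \inf_{\omega \in \mathcal{H} (X, L)} \cmu^\lambda (\omega). \]

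Inoue assigns to each test configuration an entropy defined by equivariant intersection numbers, and proves for all $\lambda \in \mathbb{R}$ that
\begin{equation}
\label{minimax}
\sup_{\text{test configurations}} \cmu^\lambda ~\le~ \Pmu^\lambda (X, L)
\end{equation}
(\cite[Theorem 1.5]{Ino1}).
He regards $-\lambda$ as a temperature.
At high temperature $\lambda \le 0$, he shows that the minimizers of $\cmu^\lambda$ are the $\mu^\lambda$-cscK metrics, and conjectures equality in (\ref{minimax}).
The algebraic side is developed in \cite{Ino2, Ino3}.
For recent work on the related problems of existence of canonical metrics and of the lower bound of the Calabi functional, see \cite{BJ2, Tru, His}.

Much less is known at low temperature $\lambda > 0$, although this is the range where the entropy controls collapsing.
The main exception is a Fano manifold with $L = -K_X$ and $\lambda = 2\pi$, for which Dervan--Sz\'ekelyhidi \cite{DS} compute $\Pmu^\lambda$ algebraically.
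We assume $\lambda > 0$ throughout.

\subsubsection{Degenerations of canonical metrics}

Let $(S, 0)$ be a smooth pointed algebraic curve with a local coordinate $t$.
A \textit{degeneration} is a smooth projective family of connected polarized $n$-folds $(X_t, L_t)$ over $S \setminus 0$.
We always take $t$ small and put
\[ \ell := - \log |t|^2. \]

The behaviour of K\"ahler--Einstein metrics as $t \to 0$ has been studied extensively.
Calabi--Yau metrics stay non-collapsed if and only if the family has a filling with klt singularities, by Wang, Tosatti and Takayama \cite{Wan, Tos, Tak}.
See Song \cite{Son} for the canonically polarized case.
In the collapsing Calabi--Yau case, Li--Tosatti \cite{LT} prove that the diameter is comparable to $\ell^{1/2}$.
One expects that most of $X_t$ is fibred over the $d$-dimensional essential skeleton, and that each fibre contains $d$ circles of length $\ell^{-1/2}$ (cf. \cite{KS, GW, Li}).
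A unit ball would then have volume $\ell^{-d/2}$.

These results concern one metric on each fibre, and use its Ricci curvature in an essential way.
To bound $\Pmu^\lambda$ from below, we must deal with all K\"ahler metrics.

\subsection{Main concepts and results}

\subsubsection{Polarized models}
\label{models}

A \textit{polarized model} of a degeneration is an extension $(\cX, \cL)$ over $S$ such that $\cX$ is normal and projective over $S$, the pair $(\cX, \cX_0)$ is log canonical, and $\cL$ is a relatively ample $\mathbb{Q}$-line bundle.
We call it \textit{minimal} if $K_\cX$ is relatively semiample.
For a log resolution $p: \cY \to \cX$, write
\[ \cY_0 = \sum_i b_i D_i, \qquad K_\cY + \sum_i D_i = p^* (K_\cX + \cX_0) + \sum_i a_i D_i, \]
so that $a_i \ge 0$.
We call $D_i$ \textit{essential} if $a_i = 0$.
We define $d = d (\cX) \in \{ 0, \ldots, n \}$ by letting $d+1$ be the largest number of essential components with a common point.
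For a minimal model, $d$ is the dimension of the essential skeleton \cite{NX}.

Our statements are not affected by a finite base change, and we allow one freely.
Then every degeneration has a polarized model, by semistable reduction \cite{KKMS}.
There is a minimal one when $L_t = K_{X_t}$ \cite{BCHM}, and when $X_t$ is \textit{Calabi--Yau}, i.e. $K_{X_t}$ is torsion \cite{KX}.
When $L_t = -K_{X_t}$, there is a polarized model with $d = 0$ \cite[Theorem 1]{LX}.

\subsubsection{Main results}

Our main theorem determines the growth of the entropy in the three classical cases.

\begin{thm}
\label{main}
Let $(X_t, L_t)$ be a degeneration of Calabi--Yau manifolds or of canonically polarized manifolds, or more generally one with a minimal polarized model.
Let $d$ be the dimension of its essential skeleton.
Then for every $\lambda > 0$ there is a constant $C$ such that
\[ \Big| \Pmu^\lambda (X_t, L_t) - \frac{\lambda d}{2} \log \ell \Big| \le 2n \lambda \log (1 + d \log \ell) + C. \]
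For anticanonically polarized Fano manifolds, the same holds with $d = 0$.
\end{thm}

Each of the two inequalities holds in greater generality.
The first says that no choice of metric avoids the collapse.

\begin{thm}
\label{collapse}
Let $(\cX, \cL)$ be a minimal polarized model with $d \ge 1$, and fix $\kappa \ge 1$ and $\lambda > 0$.
There is a constant $C$ such that
\[ \cmu^\lambda (\omega) \ge \lambda \Big( \frac{d}{2} \log \ell - 2n \log \log \ell \Big) - C \]
for every K\"ahler metric $\omega$ on $X_t$ with $\kappa^{-1} \le \int_{X_t} \omega^n \le \kappa$ and $([\omega]. L_t^{\cdot n-1}) \le \kappa$.
\end{thm}

The class of $\omega$ need not be $L_t$.
By \cite{KNX}, the theorem therefore applies to every polarization of every degeneration with semiample $K_{X_t}$.

The second says that a lower bound on the Ricci curvature can be imposed without changing the rate.
It applies to every degeneration.

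\begin{thm}
\label{noncollapse}
For every polarized model $(\cX, \cL)$, there are constants $k, C$ and metrics $\omega_t \in \mathcal{H} (X_t, L_t)$ such that $\Ric (\omega_t) \ge -k \omega_t$ and
\[ \vol (B (x, 1)) \ge C^{-1} \ell^{-d/2} (1 + d \log \ell)^{-2n} \quad \text{for all } x \in X_t. \]
\end{thm}

The proof of Theorem \ref{noncollapse} also gives information on the Calabi--Yau metrics themselves.

\begin{thm}
\label{CY}
Let $\omega_t \in \mathcal{H} (X_t, L_t)$ be the Ricci-flat metrics on a Calabi--Yau degeneration with $d \ge 1$.
For every $\eta > 0$ there is $C$ such that, for all small $t$ and each $\rho \in [1, \sqrt{\ell}]$, we have
\[ C^{-1} (\rho/\sqrt{\ell})^d \le \vol (B (x, \rho)) \le C (\rho/\sqrt{\ell})^d \]
for $x$ outside a set of volume at most $\eta$.
Every measured Gromov--Hausdorff limit of $(X_t, \ell^{-1} \omega_t)$ as $t \to 0$ has essential dimension $d$.
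\end{thm}

This is the dimension predicted by the Kontsevich--Soibelman conjecture, which expects the limit to be homeomorphic to the skeleton.
When $d = n$, it also follows from the much finer description of the metric in \cite{GW, Li}, whenever that description is available.
We do not know of an earlier proof for general $d$.
We do not prove the homeomorphism.

\subsubsection{Interpretation of the result: the minimax picture breaks down}

Theorem \ref{main} shows that the restriction to $\lambda \le 0$ in Inoue's conjecture is sharp in every dimension.

\begin{cor}
\label{gap}
In Theorem \ref{main}, suppose $d \ge 1$.
For every $\lambda > 0$, the difference of the two sides of (\ref{minimax}) for $(X_t, L_t)$ tends to infinity as $t \to 0$ outside a countable set.
\end{cor}

\begin{proof}
The family is defined over a countable algebraically closed field $F \subset \mathbb{C}$.
The group $\mathrm{Aut} (\mathbb{C}/F)$ acts transitively on $S (\mathbb{C}) \setminus S (F)$.
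It transports test configurations and preserves equivariant intersection numbers.
So the left side of (\ref{minimax}) is constant on this set, and it is finite by (\ref{minimax}).
The right side tends to infinity.
\end{proof}

The proof shows that $\Pmu^\lambda$ is not invariant under $\mathrm{Aut} (\mathbb{C})$.
Hence no purely algebraic invariant of $(X, L)$ can compute it.
Its behaviour in families, on the other hand, is governed by the minimal model program.

\begin{cor}
\label{klt}
The following are equivalent for a minimal polarized model.
\begin{enumerate}
\item[(a)] $\cX_0$ is a klt variety.

\item[(b)] There are $\omega_t \in \mathcal{H} (X_t, L_t)$ with a uniform lower bound on the Ricci curvature and a uniform upper bound on the diameter.

\item[(c)] For some $\lambda > 0$, $\Pmu^\lambda (X_t, L_t)$ is bounded along some sequence $t \to 0$.
\end{enumerate}
\end{cor}

\begin{proof}
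By the connectedness theorem and inversion of adjunction \cite[Theorems 5.48, 5.50]{KM}, (a) is equivalent to $d = 0$.
As the total volume is fixed, Theorem \ref{noncollapse} gives (a) $\Rightarrow$ (b).
The Bishop--Gromov inequality and Lemma \ref{Davies} give (b) $\Rightarrow$ (c), and Theorem \ref{collapse} gives (c) $\Rightarrow$ (a).
\end{proof}

The entropy bound can also be read as a statement on scalar curvature.

\begin{cor}
Let $\omega$ be as in Theorem \ref{collapse}, and let $n \ge 2$.
Suppose $s (\omega) \ge -k$ and that $\| u \|_{L^{2n/(n-1)}}^2 \le C_S (\| \nabla u \|_{L^2}^2 + \| u \|_{L^2}^2)$ for all $u$.
Then
\[ C_S^n \ge C^{-1} \ell^{d/2} (\log \ell)^{-2n}, \]
where $C$ is independent of $t$ and $\omega$.
\end{cor}

\begin{proof}
If $\| u \|_{L^2} = 1$, Jensen's inequality gives $\int u^2 \log u^2 \le n \log C_S + n \log (1 + \| \nabla u \|_{L^2}^2)$.
Hence $\cmu^1 (\omega) \le n \log C_S + C$, and we apply Theorem \ref{collapse}.
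\end{proof}

\subsubsection{Outline of the proof}

Both halves rest on the same object.
By a \textit{hole} we mean, informally, a K\"ahler potential which is very negative in some place, but whose negative region carries little Monge--Amp\`ere mass.

Under a Ricci curvature bound, short essential loops force small volume by a covering argument (cf. \cite{And}).
Section \ref{segments} provides a substitute which needs no curvature bound.
We dig a hole on a holomorphic ball that is wrapped many times around the vanishing torus.
We join the given metric to the new one by a geodesic, and use the initial velocity as a test function for $\cW^\lambda$.
Inoue's monotonicity moves the estimate to the other end of the geodesic, where we know the volume form.

Conversely, in section \ref{upper bound} we show that a ball of small volume produces a hole, and that every hole spreads over a set of volume $\ell^{-d/2}$.
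The use of an auxiliary Monge--Amp\`ere equation for non-collapsing goes back to Guo--Phong--Song--Sturm \cite{GPSS}.
Our reference metrics are of the kind used in \cite{LT}, and we use convexity along tori as in \cite{Li}.

\subsubsection{Conventions and standard facts}

We put $dd^c = \sqrt{-1} \partial \bar{\partial}$, $\Delta = \tr_\omega dd^c$, $|\partial f|^2 = \tr_\omega (\sqrt{-1} \partial f \wedge \bar{\partial} f)$ and $s (\omega) = \tr_\omega \Ric (\omega)$.
As in \cite{Ino1}, $\partial^\sharp f$ is the $(1,0)$-gradient and $\cD f = \bar{\partial} \partial^\sharp f$.
For a volume form $\Omega$, we put $\Ric (\Omega) = -dd^c \log \Omega$.
We denote by $\B_r \subset \mathbb{C}^n$ the ball of radius $r$, and put $\beta = dd^c |z|^2$.
The letters $C, c$ denote positive constants which may change from line to line, and $\asymp$ means comparable up to such constants.

We use the following facts.
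The first two are standard in pluripotential theory (cf. \cite{GZ}), the second being the uniform exponential integrability of psh functions.
The third is contained in \cite[Theorem 4]{Yau}.
\begin{enumerate}
\item[(P1)] A closed semipositive $(1,1)$-form $\alpha$ on $\B_1$ has a potential $u \le 0$ on $\B_{3/4}$ with $\int_{\B_{3/4}} |u| \beta^n \le C \int_{\B_1} \alpha \wedge \beta^{n-1}$.

\item[(P2)] Let $K$ be a compact set with non-empty interior in a domain $D \subset \mathbb{C}^n$, and let $R \ge 1$.
If $U \le 0$ is psh on $D$ and $U \le -M$ on a subset of $K$ of measure at least $e^{-R}$, then $\sup_K U \le - M/(CR)$, where $C = C (K, D)$.

\item[(P3)] Let $(X, \omega)$ be a compact K\"ahler manifold, $k > 0$, and $m_1 > 0$, $m_2 \ge 0$ be smooth top forms with $\int_X m_2 < \int_X \omega^n$.
Then $(\omega + dd^c v)^n = e^{kv} m_1 + m_2$ has a smooth solution with $\omega + dd^c v > 0$.
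\end{enumerate}

\section{$W$-entropy along geodesic segments}
\label{segments}

In this section, $X$ is a compact K\"ahler manifold and $\Omega$ is a smooth positive volume form with
\[ \int_X \Omega = 1, \qquad \Ric (\Omega) \le 0. \]

\subsection{Comparison of the two ends}

The following estimates the entropy of $\omega$ using only the volume form of a second metric.

\begin{prop}
\label{two ends}
Let $\omega$ and $\omega_v = \omega + dd^c v$ be K\"ahler metrics, and let $\lambda, T > 0$.
There is $h \in C^\infty (X)$ with
\begin{equation}
\label{h}
h \le - v/T, \qquad Z := \int_X e^h \omega_v^n \ge \frac{1}{2} \int_X e^{-v/T} \omega^n,
\end{equation}
such that the probability measure $\nu = Z^{-1} e^h \omega_v^n$ satisfies
\begin{equation}
\label{segment inequality}
\cmu^\lambda (\omega) \ge \lambda \Ent (\nu | \omega_v^n) - \frac{1}{T} \Ent (\nu | \Omega).
\end{equation}
\end{prop}

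We work with $\varepsilon$-geodesics, as in Chen's proof of the convexity of the K-energy when $c_1 (X) \le 0$.
By \cite{Chen}, for $\varepsilon \in (0, 1]$ there is a smooth path of K\"ahler metrics $\omega_r = \omega + dd^c \phi_r$, $r \in [0, T]$, with $\phi_0 = 0$, $\phi_T = v$ and
\[ \varrho \, \omega_r^n = \varepsilon \Omega, \qquad \varrho := \ddot{\phi} - |\partial \dot{\phi}|^2. \]
Norms and Laplacians along the path are those of $\omega_r$.
Put $f_r := - \dot{\phi}_r$.
As $\phi_r$ is convex in $r$, we have
\begin{equation}
\label{convexity}
f_T \le - v/T \le f_0.
\end{equation}
For a large $M'$ independent of $\varepsilon$, the path $rv/T + M' r (r-T)$ is a subsolution, so it lies below $\phi_r$.
Together with the convexity, this gives $|f_r| \le M$ with $M$ independent of $\varepsilon$.
The constants in $O (\varepsilon)$ below may depend on $\omega, v, \Omega, T$.

\begin{lem}
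\label{monotonicity}
The function $P (r) := \int_X (s (\omega_r) + |\partial f_r|^2) e^{f_r} \omega_r^n$ satisfies $P (r) \ge P (0) - O (\varepsilon)$.
\end{lem}

\begin{proof}
We split the velocity of the pair $(\phi, f)$ as $(\dot{\phi}, \dot{f}) = (-f, -|\partial f|^2) + (0, -\varrho)$.

The first part contributes $\int_X |\cD f|^2 e^f \omega_r^n \ge 0$ to $P'$.
This is \cite[Proposition 3.1]{Ino1}, and it can be checked as follows.
Consider a variation $(\psi, \re (\partial f, \partial \psi))$ and pull back by the flow of $-\re \partial^\sharp \psi$.
Then $\omega_r$ and $f$ are fixed to first order, while $s$ and $|\partial f|^2$ vary by $-\re \cD^* \cD \psi$ and $\re (\cD \psi, \partial^\sharp f \otimes \bar{\partial} f)$, respectively.
Since $\cD e^f = (\cD f + \partial^\sharp f \otimes \bar{\partial} f) e^f$, the variation of $P$ is $- \re \int_X (\cD \psi, \cD f) e^f \omega_r^n$.
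Now take $\psi = -f$.

The second part contributes $- \int_X \varrho (s - 2 \Delta f - |\partial f|^2) e^f \omega_r^n$.
Put $F := \log (\omega_r^n/\Omega)$, so that $\varrho = \varepsilon e^{-F}$ and
\begin{equation}
\label{scalar}
s (\omega_r) = \tr_{\omega_r} \Ric (\Omega) - \Delta F \le - \Delta F.
\end{equation}
Integrating by parts, we get
\begin{align*}
P' (r)
&\ge \varepsilon \int_X (\Delta F + 2 \Delta f + |\partial f|^2) e^{f-F} \omega_r^n
\\
&= \varepsilon \int_X \big( |\partial F|^2 + \re (\partial F, \partial f) - |\partial f|^2 \big) e^f \Omega
\ge - \frac{5}{4} \varepsilon \int_X |\partial f|^2 e^f \Omega.
\end{align*}
Since $|\partial f|^2 e^f \le - \dot{f} e^f = - \partial_r e^f$, we conclude $P (r) \ge P (0) - \frac{5}{4} \varepsilon e^M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{two ends}]
For a smooth function $g$ on $\mathbb{R}$, we have
\[ \frac{d}{dr} \int_X g (f) \omega_r^n = \int_X \big( g' (f) \dot{f} - g (f) \Delta f \big) \omega_r^n = - \varepsilon \int_X g' (f) \Omega. \]
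Put $Z_r := \int_X e^{f_r} \omega_r^n$ and $\nu_r := Z_r^{-1} e^{f_r} \omega_r^n$.
It follows that
\begin{equation}
\label{conservation}
Z_T = Z_0 + O (\varepsilon), \qquad \Ent (\nu_T | \omega_v^n) = \Ent (\nu_0 | \omega^n) + O (\varepsilon).
\end{equation}

Next consider
\[ E (r) := \int_X (f + F) e^f \omega_r^n = Z_r \big( \Ent (\nu_r | \Omega) + \log Z_r \big). \]
We have $e^f \omega_r^n = e^{f+F} \Omega$ and $\partial_r (f + F) = - \varrho - e^{-f} \Delta e^f$.
Hence
\[ E' (r) = \int_X (|\partial f|^2 - \Delta F) e^f \omega_r^n - \varepsilon \int_X (1 + f + F) e^f \Omega \ge P (r) - O (\varepsilon), \]
where we used (\ref{scalar}) and $F \Omega \le \omega_r^n$.
Lemma \ref{monotonicity} now gives $T P (0) \le E (T) - E (0) + O (\varepsilon)$.
We have $\Ent (\nu_0 | \Omega) \ge 0$, and $\log Z_r$ and $\Ent (\nu_T | \Omega)$ are bounded independently of $\varepsilon$.
Therefore
\[ P (0)/Z_0 \le T^{-1} \Ent (\nu_T | \Omega) + O (\varepsilon). \]
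We insert this and (\ref{conservation}) in the expression (\ref{W}) for $\cW^\lambda (\omega, f_0)$.
For small $\varepsilon$ the error is absorbed by the term $\lambda (n + \log n!)$, so (\ref{segment inequality}) holds for $h := f_T$.
Finally, (\ref{h}) follows from (\ref{convexity}) and (\ref{conservation}).
\end{proof}

\subsection{A collapsing criterion}

\begin{thm}
\label{criterion}
Let $\kappa \ge 1$, $N \ge 3$, and let $\omega$ be a K\"ahler metric with $V := \int_X \omega^n \in [\kappa^{-1}, \kappa]$.
Suppose there are holomorphic maps $j_1, \ldots, j_N: \B_1 \to X$ with disjoint images such that
\[ j_a^* \Omega \ge \kappa^{-1} \beta^n, \qquad (j_a)_* \beta^n \le \kappa N \Omega, \qquad \sum_a \int_{\B_1} j_a^* \omega \wedge \beta^{n-1} \le \kappa N. \]
Then $\cmu^\lambda (\omega) \ge \lambda (\log N - 2n \log \log N) - C$, where $C$ depends only on $n, \kappa, \lambda$.
\end{thm}

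Most of the images have measure $O (N^{-1})$, so the first condition forces these maps to wrap about $N$ times.

\begin{proof}
Put $A := \log N$ and $G := \log (\Omega/\omega^n)$.
We have
\[ \int_X (s (\omega) + |\partial G|^2) \Omega = \int_X \tr_\omega \Ric (\Omega) \, \Omega \le 0. \]
So the test function $G$ gives $\cmu^\lambda (\omega) \ge \lambda \int_X G \Omega \ge - \lambda \log V$.
We may thus assume that $N$ is large and that $\int_X G \Omega \le A$.
Then the positive part of $G$ satisfies $\int_X G_+ \Omega \le A + V \le 2A$.

(1) \textit{Choice of a ball.}
Each of the inequalities
\[ \Omega (j_a (\B_1)) \le \frac{4}{N}, \qquad \int_{\B_1} (G_+ \circ j_a) \beta^n \le 8 \kappa A, \qquad \int_{\B_1} j_a^* \omega \wedge \beta^{n-1} \le 4 \kappa \]
fails for at most $N/4$ indices.
Fix a map $j = j_a$ satisfying all three, and take the potential $u \le 0$ of $j^* \omega$ given by (P1).
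On a set $E \subset \B_{1/4}$ of at least half the measure of $\B_{1/4}$, we have $u \ge -C$ and $G \circ j \le CA$.
Hence
\begin{equation}
\label{volume of E}
\int_{j (E)} \omega^n \ge e^{-CA} \Omega (j (E)) \ge \frac{e^{-CA}}{\kappa N} \int_E \beta^n \ge e^{-C' A}.
\end{equation}

(2) \textit{Digging a hole.}
The map $j$ is a local biholomorphism.
Take a smooth function $\chi: X \to [0,1]$ which is supported in $j (\B_1)$ and equals $1$ on $j (\B_{1/2})$.
Put $\Lambda := C_1 A^2$, with $C_1$ to be chosen.
For large $N$ we have $4 \Lambda^n/N < V$, so by (P3) we can solve
\begin{equation}
\label{digging}
\omega_v^n = (e^v + \Lambda^n \chi) \Omega.
\end{equation}
The function $U := u + v \circ j$ is psh, and
\[ \int_{\B_{3/4}} e^U \beta^n \le \kappa N \int_X e^v \Omega \le \kappa N V. \]
Thus $U \le A + C$ on $\B_{1/2}$.
On this ball we have $(dd^c U)^n \ge \kappa^{-1} \Lambda^n \beta^n$, so $U - \kappa^{-1/n} \Lambda |z|^2$ is subharmonic by the inequality of arithmetic and geometric means.
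The maximum principle gives $U \le A + C - c \Lambda$ on $\B_{1/4}$.
Therefore $v \le A + C - c \Lambda$ on $j (E)$.
By (\ref{volume of E}), we can fix $C_1 = C_1 (n, \kappa)$ so that
\[ \int_X e^{-v/A} \omega^n \ge 2N. \]

(3) \textit{The entropy of the hole.}
We apply Proposition \ref{two ends} with $T = A$.
By (\ref{h}), we have $\nu \le N^{-1} e^{-v/A} \omega_v^n$.
It follows that
\[ \nu \{ v > -A \} \le C/N, \qquad \int_X v_+ d\nu \le CA/N \le C. \]
On the other hand, (\ref{digging}) shows that the $\omega_v^n$-measure of $\{ v \le -A \}$ is at most $m := 5 \Lambda^n/N$, and $m < 1$ for large $N$.
We use Jensen's inequality
\[ \Ent (\nu | \omega_v^n) \ge \int_X g \, d\nu - \log \int_X e^g \omega_v^n \]
with $g = \log (1/m) \cdot 1_{\{ v \le -A \}}$.
This yields
\[ H := \Ent (\nu | \omega_v^n) \ge (1 - C/N) \log (1/m) - \log (1 + V) \ge A - 2n \log A - C. \]
Again by (\ref{digging}), we have
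\[ \Ent (\nu | \Omega) = H + \int_X \log (e^v + \Lambda^n \chi) d\nu \le H + 2n \log A + C. \]
So (\ref{segment inequality}) gives $\cmu^\lambda (\omega) \ge (\lambda - A^{-1}) H - C$.
As we may assume $A \ge \lambda^{-1}$, this is at least $\lambda (A - 2n \log A) - C$.
\end{proof}

\section{$\mu$-entropy along degenerations}

We fix a polarized model $(\cX, \cL)$ and work over a small closed disc around $0 \in S$.
Constants are independent of $t$.

\subsection{Preparations}

\subsubsection{Charts}

We take a log resolution $p: \cY \to \cX$ which is a composition of blow-ups with centres over $0$.
Let $s_i$ be the canonical section of $\mathcal{O} (D_i)$.
We choose hermitian metrics so that $y_i := - \log |s_i|^2 \ge 1$, and put
\[ y := (y_i)_i, \qquad Y := \sum_i a_i y_i. \]
On $X_t$ we have $\sum_i b_i y_i = \ell + O (1)$, and hence $y_i \le 2\ell$.
The forms $dd^c y_i$ on $X_t$ are restrictions of fixed smooth forms on $\cY$.

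A \textit{chart} is a unit polydisc in $\cY$ with coordinates $(z_0, \ldots, z_q, w_1, \ldots, w_{n-q})$, defined near its closure, in which $t$ is a constant multiple of $z_0^{b_0} \dotsb z_q^{b_q}$.
Here we renumber the components so that $D_i = \{ z_i = 0 \}$.
Then $y_i + \log |z_i|^2$ is smooth for $i \le q$, and the other $y_i$ are smooth.
The \textit{core} of the chart is the concentric polydisc of radius $e^{-3}/n$.
A chart is \textit{deep} if $q = d$ and $D_0, \ldots, D_d$ are essential.
We fix finitely many charts, including a deep one, whose cores cover $\cY_0$.
These cores also cover $X_t$.

For a point $x \in X_t$ in a chart, we put
\[ J_x (\zeta, w) := \big( z_0 (x) e^{- \sum_{i \ge 1} b_i \zeta_i/b_0}, z_1 (x) e^{\zeta_1}, \ldots, z_q (x) e^{\zeta_q}, w \big). \]
Where it stays in the chart, $J_x$ is a local biholomorphism to $X_t$.
It has period $2\pi b_0$ in each $\im \zeta_i$, and is injective on $\{ 0 \le \im \zeta_i < 2\pi \}$.

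\subsubsection{Reference metrics and volume forms}

Let $\omega_\cX$ be a Fubini--Study form in the class of $\cL$.
We write a multiple of $K_\cX$ as a difference of two globally generated line bundles, the second being trivial if the model is minimal.
Their Fubini--Study metrics define smooth volume forms $\Omega_t$ on $X_t$.
For some constant $k \ge 1$, we have
\begin{equation}
\label{Ricci of Omega}
\Ric (\Omega_t) \ge - \frac{k}{2} \omega_\cX,
\end{equation}
and $\Ric (\Omega_t) \le 0$ if the model is minimal.
We put $\bO_t := \Omega_t/\int_{X_t} \Omega_t$ and $m_t := e^Y \Omega_t$.
By the definition of $a_i$, we have in each chart
\begin{equation}
\label{log volume}
m_t \asymp | d \log z_1 \wedge \dotsb \wedge d \log z_q \wedge dw_1 \wedge \dotsb \wedge dw_{n-q} |^2,
\end{equation}
for any choice of the omitted coordinate $z_0$.

Some $p$-ample divisor is supported in $\cY_0$.
Hence there is a K\"ahler form $\gamma$ on $\cY$ whose restriction to $X_t$ is $\omega_\cX + dd^c (u_0 + \sum_i e_i y_i)$, for some $u_0 \in C^\infty (\cY)$ and $e_i \in \mathbb{R}$.
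For a small constant $c_0 > 0$, we put
\[ \gamma_t := \gamma|_{X_t} + \frac{c_0}{\ell} dd^c \sum_i y_i^2. \]

\begin{lem}
\label{local estimates}
We have the following.
\begin{enumerate}
\item $\gamma_t = \omega_\cX + dd^c \psi_t$ with $|\psi_t| \le C \ell$, and
\[ \gamma_t \asymp \gamma + \ell^{-1} \sum_i \sqrt{-1} \partial y_i \wedge \bar{\partial} y_i. \]
In a chart, we may replace the $\partial y_i$ here with $d \log z_0, \ldots, d \log z_q$.

\item $\omega_\cX^n \le C \Omega_t$ and $c \ell^{-n} m_t \le \gamma_t^n \le C m_t$.

\item For $\theta > 0$, $\sigma \ge 1$ and any vector $y^*$, we have
\[ \int_{\{ |y - y^*| \le \sigma \}} e^{-\theta Y} m_t \le C_\theta \sigma^d. \]
Moreover, $\int_{X_t} e^{-\theta Y} m_t \le C_\theta \ell^d$ and $\int_{X_t} \Omega_t \asymp \ell^d$.
\end{enumerate}
\end{lem}

The asymptotics of $\int \Omega_t$ is well known (cf. \cite{BJ1}).

\begin{proof}
(1) We have $dd^c y_i^2 = 2 y_i dd^c y_i + 2 \sqrt{-1} \partial y_i \wedge \bar{\partial} y_i$.
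Since $y_i \le 2 \ell$, the first terms are absorbed by $\gamma$ when $c_0$ is small.
In a chart, each $\partial y_i$ is either smooth or differs from $- d \log z_i$ by a smooth form.

(2) For local holomorphic functions $g_1, \ldots, g_n$ on $\cX$, a power of $dt \wedge dg_1 \wedge \dotsb \wedge dg_n$ is a holomorphic multiple of a local generator of a multiple of $K_\cX$, by normality.
This gives the first bound.
The second follows from (1) and (\ref{log volume}).

(3) We use (\ref{log volume}), choosing $z_0$ essential if the chart has an essential coordinate.
Then at most $d$ of $z_1, \ldots, z_q$ are essential.
Each of those contributes a factor $C \sigma$ to the integral, and each of the others a bounded factor.
Taking $\sigma = C\ell$ gives the global bound.
The lower bound on $\int \Omega_t$ comes from a deep chart.
\end{proof}

\subsubsection{Cells}

Let $d \ge 1$ and $\sigma \ge \sqrt{\ell}$.
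Let $x \in X_t$ be a point of a deep chart with $- \log |z_i (x)| > \sigma \sum_l b_l$ for $i = 0, \ldots, d$.
The \textit{cell of size $\sigma$} at $x$ is the map
\[ j: \B_1 \to X_t, \qquad j (\zeta, w) := J_x (\sigma \zeta, w). \]

\begin{lem}
\label{cells}
Put $r := \sigma/\ell$ and $\rho := \sigma/\sqrt{\ell} \ge 1$.
\begin{enumerate}
\item We have $j^* \bO_t \asymp \rho^{2d} \beta^n$, $\bO_t (j (\B_1)) \le C r^d$ and $j_* \beta^n \le C r^{-d} \bO_t$.

\item We have $j_* (1_{\B_{1/2}} \beta^n) \ge c r^{-d} \bO_t$ on $j (\B_{1/4})$.

\item For every K\"ahler form $\omega$ on $X_t$, we have
\[ \int_{\B_1} j^* \omega \wedge \beta^{n-1} \le C \rho^2 r^{-d} \int_{j (\B_1)} \omega \wedge \gamma_t^{n-1}. \]
\end{enumerate}
\end{lem}

\begin{proof}
The first two claims of (1) follow from (\ref{log volume}) and Lemma \ref{local estimates} (3).
Every point has at most $C \sigma^d$ preimages, and a point of $j (\B_{1/4})$ has at least $c \sigma^d$ preimages in $\B_{1/2}$.
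Since $\sigma^d \rho^{-2d} = r^{-d}$, we get the rest of (1) and (2).

By Lemma \ref{local estimates} (1), we have $j^* \gamma_t \ge c (\rho^2 dd^c |\zeta|^2 + dd^c |w|^2)$.
Hence $j^* (\omega \wedge \gamma_t^{n-1}) \ge c \rho^{2d-2} j^* \omega \wedge \beta^{n-1}$, and (3) follows from the bound on the number of preimages.
\end{proof}

\subsection{Lower bound of the $\mu$-entropy}

\begin{proof}[Proof of Theorem \ref{collapse}]
In a deep chart, take one cell of size $\sqrt{\ell}$ for each value of $(- \log |z_i (x)|)_{i=1}^d$ in $(3 \sqrt{\ell} \mathbb{Z})^d \cap [c \ell, 2c \ell]^d$, where $c$ is small.
We obtain $N \asymp \ell^{d/2}$ cells with disjoint images.
We have $\Ric (\bO_t) \le 0$ and $\int_{X_t} \omega \wedge \gamma_t^{n-1} \le \kappa$.
Lemma \ref{cells}, with $\rho = 1$ and $r^{-d} \asymp N$, shows that the hypotheses of Theorem \ref{criterion} hold with a constant independent of $t$ and $\omega$.
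\end{proof}

\subsection{Upper bound of the $\mu$-entropy}
\label{upper bound}

\subsubsection{Twisted K\"ahler--Einstein metrics}

For $\epsilon \in (0, 1/2]$, we put
\[ \hat{\omega}_t := (1-\epsilon) \omega_\cX + \epsilon \gamma_t = \omega_\cX + \epsilon dd^c \psi_t. \]
By (P3), there is a metric $\omega_t = \hat{\omega}_t + dd^c \varphi$ with
\[ \omega_t^n = e^{k \varphi} \Omega_t. \]
By (\ref{Ricci of Omega}), we have $\Ric (\omega_t) = \Ric (\Omega_t) + k \hat{\omega}_t - k \omega_t \ge - k \omega_t$.

The reference metric gives volume to all components of $\cY_0$.
We show that for small $\epsilon$ the metric $\omega_t$ gives volume only to the essential ones.

\begin{prop}
\label{barrier}
If $\epsilon$ is small enough, then $k \varphi \le Y/2 + C$.
In particular, $\omega_t^n \le C e^{-Y/2} m_t$.
\end{prop}

\begin{proof}
Constants in this proof are independent of $\epsilon$.
At a maximum point of $\varphi + \epsilon \psi_t$, we have $\omega_t^n \le \omega_\cX^n \le C \Omega_t$, so that $\varphi \le C$ there.
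It follows that
\begin{equation}
\label{rough}
\varphi \le C + C \epsilon \ell \quad \text{on } X_t.
\end{equation}

Consider $g (s) := s - s^2/(8\ell) + \log s$ on $[1, 2\ell]$.
It satisfies
\[ 3s/4 \le g \le 2s, \qquad 0 \le g' \le 2, \qquad g'' = - (4\ell)^{-1} - s^{-2}. \]
Fix $\alpha > 0$ such that $4 k \alpha \le a_i$ whenever $a_i > 0$.
Put $\Psi := \alpha \sum_{a_i > 0} g (y_i)$, so that $0 \le k \Psi \le Y/2$.
It suffices to bound $\varphi - \Psi$ at its maximum point $x$.
At this point, we have
\begin{equation}
\label{max point}
0 < \omega_t \le \hat{\omega}_t + dd^c \Psi \le C \gamma_t.
\end{equation}
Let $y_l (x) \ge c \ell$ be the largest of the $y_i (x)$.
If $D_l$ is not essential, then $\Psi (x) \ge c \ell$, and (\ref{rough}) gives the bound for small $\epsilon$.

Suppose $D_l$ is essential.
We claim that $y_i (x) \le C$ for every non-essential $D_i$.
Take a chart containing $x$.
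If $y_i (x)$ is large, both $D_i$ and $D_l$ are coordinate hyperplanes, and the vector
\[ \xi := b_l z_i \frac{\partial}{\partial z_i} - b_i z_l \frac{\partial}{\partial z_l} \]
is tangent to $X_t$.
At $x$, fixed smooth $(1,1)$-forms on $\cY$ are $O (e^{-y_i})$ on $\xi$.
Moreover, $|\xi y_i|^2 \ge 1/2$, and the derivatives of all components of $y$ along $\xi$ are bounded.
So the value of $\hat{\omega}_t + dd^c \Psi$ on $\xi$ is at most
\[ C e^{-y_i} + \frac{C \epsilon}{\ell} - \frac{\alpha}{2} \Big( \frac{1}{4\ell} + \frac{1}{y_i^2} \Big). \]
For small $\epsilon$ and large $y_i (x)$ this is negative, contradicting (\ref{max point}).
This proves the claim.

Thus $Y (x) \le C$.
By (\ref{max point}) and Lemma \ref{local estimates} (2), we have $e^{k \varphi} \Omega_t \le C m_t \le C \Omega_t$ at $x$, and hence $\varphi (x) \le C$.
\end{proof}

We fix such an $\epsilon$ from now on, so that $\hat{\omega}_t \asymp \gamma_t$.

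\subsubsection{Small balls produce holes}

\begin{lem}
\label{hole}
Let $\hat{\omega}$ and $\omega = \hat{\omega} + dd^c \varphi$ be K\"ahler metrics on a compact manifold $X$, with $\Ric (\omega) \ge - k \rho^{-2} \omega$.
Let $B = B (x, \rho)$ be a ball for $\omega$, and let $\Lambda \ge 2$ satisfy $\Lambda^n \int_{3B} \omega^n < \int_X \omega^n$.
Then there is a smooth $\hat{\omega}$-psh function $v \le 0$ such that
\[ \int_{\{ v \le -1 \}} \hat{\omega}^n \le 2 \Lambda^n \int_{3B} \omega^n, \qquad v \le \varphi - \inf_X \varphi - c \Lambda \rho^2 \ \text{ on } B, \]
where $c = c (n, k) > 0$.
\end{lem}

\begin{proof}
Take a smooth function $\chi: X \to [0, 1]$ which is supported in $3B$ and equals $1$ on $2B$.
By (P3), we solve
\[ (\hat{\omega} + dd^c v)^n = e^v \hat{\omega}^n + \Lambda^n \chi \omega^n. \]
The maximum principle gives $v \le 0$.
Integrating the equation, we get $\int_X (1 - e^v) \hat{\omega}^n = \Lambda^n \int_X \chi \omega^n$, which implies the first inequality.

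On $2B$, the inequality of arithmetic and geometric means gives $\Delta_\omega (v - \varphi) \ge n (\Lambda - 1) \ge n \Lambda/2$.
Let $x' \in B$.
By the Laplacian comparison theorem, $v - \varphi - c \Lambda \, \mathrm{dist} (x', \cdot)^2$ is strictly subharmonic on $B (x', \rho)$ in the sense of distributions.
Its maximum on the closed ball is therefore attained at distance $\rho$ from $x'$.
This gives the second inequality at $x'$.
\end{proof}

\subsubsection{Holes spread}

\begin{lem}
\label{spread}
There is a constant $C_2$ with the following property.
Let $R \ge \max (2, d \log \ell)$ and let $v \le 0$ be a smooth $\hat{\omega}_t$-psh function.
Suppose $v \le - C_2 R^2$ on a set $E \subset \{ Y \le R \}$ with $m_t (E) \ge e^{-R}$.
Then
\[ \int_{\{ v \le -1 \}} \hat{\omega}_t^n \ge
\begin{cases}
c \ell^{-d/2} & \text{if } R \le \ell^{1/4},
\\
c R^{-4n} & \text{if } R > \ell^{1/4}.
\end{cases} \]
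\end{lem}

\begin{proof}
For $x \in X_t$ in the core of a chart, we number the coordinates so that $|z_0 (x)|$ is the smallest of the $|z_i (x)|$.
Then the numbers $\eta_i := - \log |z_i (x)|$ satisfy $\eta_i \ge 3$ and $\eta_0 \ge c \ell$.
So $J_x$ is defined on the tube
\[ D := \{ \re \zeta \in \Pi, ~ |w_l| < 1 \}, \qquad \Pi := \prod_{i=1}^q \big( -2 \sqrt{\ell}, \min (\eta_i, 2 \sqrt{\ell}) \big). \]
Put $K := \{ |\re \zeta_i| \le 1, ~ |\im \zeta_i| \le \pi b_0, ~ |w_l| \le 1/2 \} \subset D$.

The set $\{ Y \le R \}$ is covered by at most $C \ell^d R^n$ sets $J_x (K)$ with $Y (x) \le R$.
To see this, divide the range of $(\eta_1, \ldots, \eta_q)$ into unit cubes, each of which requires at most $b_0$ such sets.
We have $\eta_i \le CR$ for non-essential $D_i$.
If $D_0$ is essential, at most $d$ of the other coordinates are essential, and otherwise $\ell \le CR$.
The count follows in both cases.
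Hence there is an $x$ with $Y (x) \le R$ such that $J_x^{-1} (E) \cap K$ has Euclidean measure at least $e^{-CR}$.

The function
\[ \Xi := \sum_{i=0}^q |z_i \circ J_x|^2 + |w|^2 + \ell^{-1} \sum_{i=1}^q (\re \zeta_i)^2 \]
is bounded on $D$, and $J_x^* \hat{\omega}_t \le C dd^c \Xi$ by Lemma \ref{local estimates} (1).
So there is a psh function $U = v \circ J_x + C \Xi - C'$ on $D$ with $U \le v \circ J_x \le U + C'$.
We apply (P2) on a fixed neighbourhood of $K$ and get
\[ \sup_K U \le - c \, C_2 R. \]
For large $C_2$, this implies $v \le -1$ on $J_x (K)$.
That set has $\hat{\omega}_t$-volume at least $c \ell^{-n}$ by Lemma \ref{local estimates} (2), which settles the case $R > \ell^{1/4}$.

Now suppose $R \le \ell^{1/4}$.
Then $D_0$ is essential, and $\eta_i \le C_3 R < 2 \sqrt{\ell}$ for non-essential $D_i$, with a constant $C_3 \ge 1$.
The function
\[ M (\xi) := \sup \{ U (\zeta, w) ~|~ \re \zeta = \xi, ~ |w_l| \le 1/2 \} \]
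is convex and non-positive on $\Pi$, and $M (0) \le \sup_K U$ by periodicity.
With $\theta := (C_3 R)^{-1}$, we get $M \le \theta M (0) \le - c \, C_2$ on $(1-\theta) \Pi$.
For large $C_2$, we conclude that $v \le -1$ on the image of the region defined by $|w_l| \le 1/2$ and
\begin{align*}
- \sqrt{\ell} < \re \zeta_i < 0 & \quad \text{for essential } D_i,
\\
\eta_i - 2 < \re \zeta_i < \eta_i - 1 & \quad \text{for non-essential } D_i.
\end{align*}
In this region, the non-essential coordinates satisfy $|z_i| \ge e^{-2}$.
By Lemma \ref{local estimates} (1), we have
\[ J_x^* \hat{\omega}_t^n \ge c \prod_{i=1}^q (|z_i|^2 + \ell^{-1}) \beta^n. \]
So each non-essential coordinate contributes at least a constant factor to the volume, and each essential one at least $\sqrt{\ell} \cdot \ell^{-1}$.
At most $d$ of $z_1, \ldots, z_q$ are essential, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noncollapse}]
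Let $B$ be a unit ball for $\omega_t$ of the smallest volume, and put $\delta := \int_B \omega_t^n$.
The Bishop--Gromov inequality gives $\int_{3B} \omega_t^n \le C \delta$.
For a large constant $C_0$, we put
\[ R := 4 \log (\ell^d/\delta) + C_0. \]
As $\delta$ is bounded above, we have $R \ge \max (2, d \log \ell)$.

Since $\Delta_{\omega_t} \varphi \le n$, we have $\Delta_{\omega_t} e^{-k \varphi} \ge - kn e^{-k \varphi}$.
We use the mean value inequality under a lower Ricci bound \cite{LS}, applied on $X_t \times \mathbb{R}$ to remove the zeroth order term.
It gives
\[ e^{-k \varphi} \le C \delta^{-1} \int_{X_t} \Omega_t \le C \ell^d/\delta. \]
Thus $\inf \varphi \ge - CR$.

By Proposition \ref{barrier} and Lemma \ref{local estimates} (3), we have
\[ \int_{\{ Y > R \}} \omega_t^n \le C e^{-R/4} \ell^d \le \delta/2. \]
So $E := B \cap \{ Y \le R \}$ satisfies $m_t (E) \ge c \delta \ge e^{-R}$.
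Moreover, $\varphi \le CR$ on $E$.

Put $\Lambda := C_4 R^2$ for a large constant $C_4$.
If the hypothesis of Lemma \ref{hole} fails, then $R^{2n} \delta \ge c$.
Otherwise that lemma gives a function $v$ with $v \le - C_2 R^2$ on $E$, to which Lemma \ref{spread} applies.
In both cases, we obtain
\[ R^{2n} \delta \ge c \ell^{-d/2} \ \text{ if } R \le \ell^{1/4}, \qquad R^{6n} \delta \ge c \ \text{ if } R > \ell^{1/4}. \]
Either inequality implies $R \le 6 d \log \ell + 24 n \log R + C$, so that $R \le C (1 + d \log \ell)$.
For small $t$ we are therefore in the first case, and the theorem follows.
\end{proof}

\subsubsection{Proof of the main theorem}

We recall the standard passage from volume to entropy.

\begin{lem}
\label{Davies}
If $\Ric (\omega) \ge - k \omega$ and every unit ball has volume at least $\delta$, then $\cmu^\lambda (\omega) \le \lambda \log (1/\delta) + C (n, k, \lambda)$.
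\end{lem}

\begin{proof}
By \cite{LY}, the heat kernel satisfies $p_{2/\lambda} (x, x) \le C/\delta$.
By \cite[Theorem 2.2.3]{Dav}, for all $\tau > 0$ and $u \ge 0$ with $\| u \|_{L^2} = 1$ we have
\[ \int_X u^2 \log u^2 \le 2 \tau \int_X |\nabla u|^2 + \log \sup_x p_{2\tau} (x, x). \]
Take $\tau = 1/\lambda$ and $u^2$ proportional to $e^f$.
Then $2 \int_X |\nabla u|^2 = \int_X |\partial f|^2 d\nu$.
Since $s (\omega) \ge - nk$, the claim follows from (\ref{W}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We take a model as in section \ref{models}.
The upper bound on $\Pmu^\lambda$ follows from Theorem \ref{noncollapse} and Lemma \ref{Davies}.
For $d \ge 1$, the lower bound is Theorem \ref{collapse}.
For $d = 0$, it follows from $\cmu^\lambda (\omega) \ge \cW^\lambda (\omega, 0)$, whose right side is a cohomological constant independent of $t$.
\end{proof}

\section{Calabi--Yau metrics}

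In this section, we prove Theorem \ref{CY}.
Take a minimal polarized model.
The form $\Ric (\Omega_t)$ is seminegative and exact, hence zero.
So $\bO_t$ is the normalized volume form of the Ricci-flat metric $\omega_t$.

\subsection{Volume of typical balls}

Put $\sigma := \rho \sqrt{\ell}$ and $r := \rho/\sqrt{\ell}$, as in Lemma \ref{cells}.
Constants may now depend on $\eta$.
We may assume $r \le r_0$ for a small $r_0 = r_0 (\eta)$, as the estimates for larger $r$ follow from those at $r_0$.

\subsubsection{Good cells and good points}

For a large constant $A$, let $X_t'$ be the set of points where $Y \le A$ and where $y_i \ge \ell/A$ for $d+1$ essential components.
The integration in the proof of Lemma \ref{local estimates} (3) gives
\[ \bO_t (X_t \setminus X_t') \le C (e^{-A/2} + A^{-1} + \ell^{-1}) \le \eta. \]
As $t \to 0$, the sets $X_t'$ accumulate on a compact set of points which lie on exactly $d+1$ components, all essential.
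So $X_t'$ is covered by the cores of finitely many deep charts.

In each of these charts, we take cells of size $\sigma$ along a net of mesh $\sigma/(10 n)$ in the variables $\log |z_i|$, one for each branch of $z_0$.
For small $r_0$, we obtain cells $j_a$ such that the sets $j_a (\B_{1/4})$ cover $X_t'$.
Any set of the form $\{ |y - y^*| \le C \sigma \}$ meets a bounded number of their images.
By Lemma \ref{cells} (3), we have
\[ \sum_a \int_{\B_1} j_a^* \omega_t \wedge \beta^{n-1} \le C \rho^2 r^{-d}. \]
Call a cell \textit{good} if its term in this sum is at most $C_5 \rho^2$.
Each image has measure at most $C r^d$.
So for large $C_5$, the union $G$ of the sets $j_a (\B_{1/4})$ over the good cells has measure at least $1 - 2\eta$.

By Lemma \ref{local estimates} (1), we also have
\[ \int_{X_t} |\partial y|^2 \omega_t^n \le C \ell \int_{X_t} \gamma_t \wedge \omega_t^{n-1} \le C \ell. \]
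Call a point $x$ \textit{good} if $G$ fills at least three quarters of $B (x, \rho)$ and the average of $|\partial y|^2$ over this ball is at most $C_6 \ell$.
By Fubini's theorem and volume doubling, for large $C_6$ the remaining points have measure at most $C (n) \eta$.
As $\eta$ is arbitrary, it suffices to consider good points.

\subsubsection{The two estimates}

Let $x$ be a good point, $B := B (x, \rho)$ and $\delta := \bO_t (B)$.
By the Poincar\'e inequality under $\Ric \ge 0$, at least half of $B$ lies in a set $\{ |y - y^*| \le C \sigma \}$.
Lemma \ref{local estimates} (3) then gives the upper bound $\delta \le C r^d$.

For the lower bound, put $\theta := \delta r^{-d}$ and assume $\theta \le e^{-1}$.
At least a quarter of $B$ lies in $G \cap \{ |y - y^*| \le C \sigma \}$.
Hence there is a good cell $j$ with $\bO_t (B \cap j (\B_{1/4})) \ge c \delta$.
By Lemma \ref{cells} (2), the set $j^{-1} (B) \cap \B_{1/2}$ has Euclidean measure at least $c \theta$.
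By (P1), $j^* \omega_t$ has a potential $u \le 0$ with $\int_{\B_{3/4}} |u| \beta^n \le C \rho^2$.

Put $\Lambda := C_7 \log (1/\theta)$.
We claim that $\Lambda^n \delta \ge c r^d$ if $C_7$ is large.
This is clear if the hypothesis of Lemma \ref{hole} fails.
Otherwise, let $v$ be the function given by that lemma with $\hat{\omega} = \omega_t$ and $\varphi = 0$.
The psh function $U := u + v \circ j \le 0$ is at most $- c \Lambda \rho^2$ on $j^{-1} (B)$.
By (P2), we get $U \le - c \, C_7 \rho^2$ on $\B_{1/2}$.
Since $u \ge - C \rho^2$ on half of $\B_{1/2}$, we have $v \circ j \le -1$ on that half.
Lemma \ref{cells} (1) and Lemma \ref{hole} now give
\[ c r^d \le \bO_t \{ v \le -1 \} \le C \Lambda^n \delta, \]
as claimed.

Thus $\theta (\log (1/\theta))^n \ge c$, and $\theta$ is bounded away from zero.
This proves the first part of Theorem \ref{CY}.

\subsection{Dimension of the limit}

Let $(Z, \mathfrak{m})$ be a measured Gromov--Hausdorff limit of $(X_t, \ell^{-1} \omega_t, \bO_t)$.
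It is compact by \cite{LT}.
By \cite{CC, CN}, there is an integer $e$, the essential dimension, such that at almost every $z \in Z$ the tangent cone is $\mathbb{R}^e$ and $\mathfrak{m} (B (z, r)) \asymp r^e$ as $r \to 0$.

Fix a small $\eta$.
For each $r \in (0, 1)$, we let $t \to 0$ in the first part of the theorem.
We find a closed set of measure at least $1/2$ on which
\[ \mathfrak{m} (B (z, 2r)) \ge c r^d, \qquad \mathfrak{m} (B (z, r/2)) \le C r^d, \]
with constants independent of $r$.
By Fatou's lemma, the points satisfying these inequalities for infinitely many $r = 2^{-i}$ form a set of measure at least $1/2$.
Therefore $e = d$.
This completes the proof of Theorem \ref{CY}. \qed

\section{Observations}

\subsection{$\mu$-cscK metrics need not minimize}

A cscK metric is a $\mu^\lambda$-cscK metric for every $\lambda$, and it minimizes $\cmu^\lambda$ when $\lambda \le 0$ (\cite[Theorem 1.4]{Ino1}).
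This fails for every $\lambda > 0$, even to leading order.

Consider curves of genus at least two which acquire a node, so that $d = 1$.
The hyperbolic metric has a closed geodesic of length comparable to $\ell^{-1}$.
A bump function on the unit neighbourhood of this geodesic gives $\cmu^\lambda \ge \lambda \log \ell - C$.
By Theorem \ref{main}, this is asymptotically twice the infimum.
So at low temperature the entropy prefers a long thin cylinder to a hyperbolic collar.

\subsection{Other polarizations}

For an arbitrary degeneration, let $d_{\min}$ be the least value of $d (\cX)$ over all polarized models after base change.
Theorem \ref{noncollapse} and Lemma \ref{Davies} give
\[ \limsup_{t \to 0} \frac{\Pmu^\lambda (X_t, L_t)}{\lambda \log \ell} \le \frac{d_{\min}}{2} \le \frac{n}{2}. \]
Thus no degeneration of polarized manifolds has a larger exponent than a maximal degeneration of Calabi--Yau manifolds.

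We have proved that the limit equals $d_{\min}/2$ when there is a minimal polarized model, and when $d_{\min} = 0$.
The remaining cases are open, because our lower bound uses a volume form with $\Ric (\Omega) \le 0$.

\begin{quest}
Do we have $\Pmu^\lambda (X_t, L_t) = \frac{1}{2} \lambda d_{\min} \log \ell + O (1)$ for every degeneration and every $\lambda > 0$?
\end{quest}

\end{document}
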